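\documentclass[11pt]{amsart}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsthm, amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\loc}{loc}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\CR}{{\mathcal R}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\Pp}{{\mathbb P}}
\renewcommand{\phi}{\varphi}
\title{Slopes and Dimension in Strongly Minimal Relics of T-convex Fields}
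\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Castle and Hasson proved that a non-locally modular strongly minimal structure definable in a $T$-convex field has a two-dimensional universe. We give a short proof, using only quantifier elimination, o-minimal calculus, and the basic theory of strongly minimal sets. The slopes of plane curves at a generic point span an algebra of matrices. We show that this algebra is a field, that its degree over the ground field is the dimension of the universe, and that this degree is not 1. Combined with Hrushovski's field configuration theorem, the argument also shows that the structure interprets an algebraically closed field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A structure $\CM$ is a \emph{definable relic} of a structure $\CN$ if its universe and basic relations are $\CN$-definable subsets of powers of $N$. Peterzil conjectured that a strongly minimal relic of an o-minimal structure is locally modular or interprets an algebraically closed field. In the second case its universe would have dimension 2. Over o-minimal fields this prediction was confirmed by Hasson, Onshuus and Peterzil \cite{HaOnPe}, who excluded dimension 1, and by Castle \cite{CasOmin}, who excluded dimensions above 2. Castle and Hasson \cite{CasHas} extended both results to the $T$-convex fields of \cite{vdDL}. The purpose of this paper is to give a short proof of their theorem.

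\begin{convention}
Let $T$ be a complete o-minimal theory expanding the theory of real closed fields. A \emph{$T$-convex field} is a pair $\CR_V=(\CR,V)$, where $\CR\models T$ and $V$ is a convex subring closed under all continuous $\emptyset$-definable functions $R\to R$. We allow $V=R$, so that o-minimal fields are included.
\end{convention}

\begin{introtheorem}[Castle--Hasson]\label{T: main}
Let $\CR_V$ be a $T$-convex field, and let $\CM=(M,\dots)$ be a definable $\CR_V$-relic which is strongly minimal and not locally modular. Then $\dim(M)=2$.
\end{introtheorem}

The proof in \cite{CasHas} has two halves, both resting on the closure detection theorem of Castle, Hasson and Ye \cite{CaHaYe}. The upper bound adapts \cite{CasOmin}. It uses a purity of ramification theorem from o-minimal algebraic topology, and splits into cases according to whether $\CM$ interprets a group. The lower bound uses codes for slopes, the field configuration theorem, and a classification of definable fields.

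We use none of these results. The only fact we quote about $T$-convex fields is quantifier elimination, and both bounds come from the following local statement (Corollary \ref{C: operations} and Theorem \ref{T: at most 2}).

\begin{introtheorem}\label{T: local field}
In Theorem \ref{T: main}, assume $\CR_V$ is sufficiently saturated. There are a field extension $K/R$ of degree $\dim(M)$, a small set $A\subset M$, and an identification of an open subset of $M$ with a neighborhood of $0$ in $K$, such that $a-b$ and $ab$ are algebraic in $\CM$ over $Aab$ for all $a,b$ near $0$.
\end{introtheorem}

Since $R$ is real closed, this gives $\dim(M)\leq 2$. If $\dim(M)=1$ then $K=R$, and a symmetry of $\CM$ makes a negative number a square.

Section \ref{S: setting} contains preliminaries. In Section \ref{S: limits} we show, by counting intersections, that algebraicity in $\CM$ passes to limits along plane curves. The main new step is in Section \ref{S: slopes}. When $n=\dim(M)>1$, a slope is an $n\times n$ matrix, so matching a given slope in a rank one family of curves means solving $n^2$ equations in $n$ unknowns. By exchanging the variable of a family with its parameter, we find a family for which $n$ of these equations can be solved by the implicit function theorem. In Section \ref{S: operations} the other equations follow, and we obtain Theorem \ref{T: local field}. Section \ref{S: one} excludes dimension 1 and completes the proof of Theorem \ref{T: main}.

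Section \ref{S: field} is not needed for Theorem \ref{T: main}. It records one more consequence of Theorem \ref{T: local field}.

\begin{introtheorem}\label{T: trichotomy}
Under the hypotheses of Theorem \ref{T: local field}, $\CM$ interprets an algebraically closed field.
\end{introtheorem}

For $V=R$, this is Peterzil's conjecture for o-minimal fields. Eleftheriou, Hasson and Peterzil \cite{ElHaPe} proved it for expansions of two-dimensional groups. The two-dimensional case without a group is left open in \cite{CasOmin}, and we do not know of another proof.

Several ideas below come from earlier work. The counting argument of Section \ref{S: limits} originates with Peterzil and Starchenko \cite{PeSt}. It was developed in \cite{HaKo,ElHaPe} and freed from the group operation in \cite{CasACF0,CaHaYe}. We need only a version for plane curves, which we prove directly. Recovering a field from slopes goes back to Zilber and Rabinovich \cite{Ra}, and our algebra $K$ is modeled on the ring of Jacobian matrices in \cite{HaKo,ElHaPe}. Coherence, and the use of a generic ternary relation in place of addition, come from \cite{CasACF0}. The local o-minimality of Lemma \ref{L: locus} and the transversality in Lemma \ref{L: subtraction} have counterparts in \cite{CasHas}. Section \ref{S: one} combines von Staudt's constructions with the linearization of algebraic dependence by differentials \cite{Ing}; compare \cite{EvHr}.

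\section{Generic Points and Plane Curves}\label{S: setting}

\textbf{Throughout, $\CR_V$ and $\CM$ are as in Theorem \ref{T: main}, and $n=\dim(M)$. Passing to an elementary extension, we assume $\CR_V$ is $\kappa$-saturated, with $\kappa$ larger than both languages. Parameter sets are small, i.e.\ of size less than $\kappa$. We fix parameters defining $\CM$ in $\CR_V$ and suppress them from the notation.}

We write `$\CR(A)$-definable' for `definable in $\CR$ over $A$', and similarly for the other structures. We use cell decomposition and o-minimal calculus as in \cite{vdD}, and \emph{smooth} means $C^k$ for all $k$. See \cite{Marker} for background on strongly minimal sets.

\subsection{Loci}

We use quantifier elimination in the following form, which is trivial if $V=R$.

\begin{fact}[{\cite[Theorem 3.10]{vdDL}}]\label{F: QE}
Every $\CR_V(A)$-definable subset of $R^m$ is a Boolean combination of $\CR(A)$-definable sets and sets $f^{-1}(V)$, where $f:R^m\to R$ is $\CR(A)$-definable.
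\end{fact}

Let $\dim(a/A)$ be the size of a $\dcl_{\CR}$-basis of the tuple $a$ over $A$. For an $\CR_V(A)$-definable set $X$, let $\dim(X)$ be the maximum of $\dim(a/A)$ for $a\in X$. Points attaining the maximum are \emph{generic in $X$ over $A$}. We omit $A$ when it is empty, and we omit $X$ when it is a power of $M$.

\begin{lemma}\label{L: locus}
Let $d=\dim(a/A)$. There is a smooth $\CR$-definable $d$-manifold containing $a$, all of whose points have the same $\CR_V$-type over $A$. It agrees near $a$ with every $d$-dimensional $\CR_V(A)$-definable set containing $a$.
\end{lemma}

\begin{proof}
Reorder $a$ as $(a_0,g(a_0))$, where $a_0\in R^d$ is a basis and $g$ is $\CR(A)$-definable. Let $Y$ be the graph of $g$. For each $k$, the map $g$ is $C^k$ near $a_0$.

Let $X\ni a$ be $\CR_V(A)$-definable, written as in Fact \ref{F: QE}. Take a cell decomposition over $A$ which partitions $Y$ and the $\CR$-definable sets involved, and makes the functions involved continuous on each cell. Since $V$ is clopen, $X$ meets each cell in a relatively open set. Moreover, $a$ is not in the frontier of any cell of dimension at most $d$, because such a frontier has dimension less than $d$. So $Y$ agrees near $a$ with the cell containing $a$, and $X$ contains a neighborhood of $a$ in $Y$. If $\dim(X)=d$, then every cell meeting $X$ has dimension at most $d$, so $X$ and $Y$ agree near $a$.

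By saturation, a single neighborhood of $a$ works for all $X$ and all $k$. Its intersection with $Y$ is the required manifold.
\end{proof}

We call the germ of this manifold at $a$ the \emph{locus} of $a$ over $A$, written $\loc(a/A)$. Taking $X$ finite in the proof shows that algebraic points have dimension 0. Thus $\dim$ is the usual algebraic dimension of $\CR_V$.

\begin{remark}\label{R: submersion}
The projection $\loc(ab/A)\to\loc(a/A)$ is a submersion with fiber $\loc(b/Aa)$. To see this, use as coordinates a basis of $ab$ extending a basis of $a$. In particular, if $\dim(b/Aa)=0$, then $\loc(ab/A)$ is the graph of a smooth map on $\loc(a/A)$.
\end{remark}

\subsection{Coherence}

\textbf{From now on, tuples and parameter sets come from $M$. The symbols $\acl$ and $\rk$ always denote algebraic closure and Morley rank in $\CM$, while $\dim$, $\loc$ and `generic' refer to $\CR_V$.}

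Computing with an $\acl$-basis gives $\dim(a/A)\leq n\cdot\rk(a/A)$. We call $a$ \emph{coherent over $A$} if equality holds. An $\CM$-definable set of rank $r$ has a projection to $M^r$ whose image contains every tuple of rank $r$ over the defining parameters. So the set has dimension $nr$, and its generic points are coherent.

\begin{lemma}\label{L: coherence}
If $a$ is coherent over $A$, and $b,c$ are tuples from $\acl(Aa)$, then $b$ is coherent over $Ac$.
\end{lemma}

\begin{proof}
We have $\dim(a/A)=\dim(c/A)+\dim(b/Ac)+\dim(a/Abc)$, and likewise for rank. Each summand is at most $n$ times the corresponding rank. Equality holds for the sum, so it holds for each summand.
\end{proof}

\subsection{A Family of Plane Curves}

Non-local modularity means that $\CM$ defines a family of rank one subsets of $M^2$, indexed by a set of rank 2, in which each member has infinite intersection with only finitely many members (see \cite[\S 2]{CasACF0}). We normalize this family. For $C\subset M^2\times M^2$, write $C_t=\{p:(p,t)\in C\}$ and $C^p=\{t:(p,t)\in C\}$.

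\begin{lemma}\label{L: family}
After naming parameters, there is an $\CM(\emptyset)$-definable set $C\subset M^2\times M^2$ of rank $3$ such that:
\begin{enumerate}
\item For all $t$, both projections $C_t\to M$ are finite-to-one. For all $p$, $\rk(C^p)\leq 1$.
\item If $Y\subset M^2$ is $\CM(A)$-definable of rank at most $1$, and $t\notin\acl(A)$, then $C_t\cap Y$ is finite.
\item If $p,q\in C_t$ and $t\notin\acl(pq)$, then $q\in\acl(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
After shrinking the index set, it has a finite-to-one projection to $M^2$. Merge the curves in each fiber, and put $C_t=\emptyset$ outside the image. Then (2) holds, since each of the finitely many strongly minimal components of $Y$ is almost contained in only finitely many $C_t$.

By (2), the indices of curves having infinite intersection with a horizontal or vertical line form a set of rank at most 1. Discard these curves. Next, only finitely many $p$ have $\rk(C^p)=2$. Otherwise, a pair $(t,t')$ of rank 4 over infinitely many such $p$ would make $C_t\cap C_{t'}$ infinite. Deleting these points from every curve gives (1).

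For (3), the set $C^p\cap C^q$ is infinite, so it contains some $t'\notin\acl(pqt)$. By (2), $q\in\acl(tt')$. Hence $\rk(q/p)+2\leq\rk(qtt'/p)=\rk(tt'/p)\leq 2$.
\end{proof}

\textbf{Fix such a set $C$.} Since $\rk(C)=3$, the sets $C_t$ and $C^p$ are infinite whenever $t$ and $p$ have rank 2. So every generic $(x,t)\in M^3$ extends to a generic point $(x,y,t)$ of $C$, and so does every generic $(x,y)\in M^2$. Conversely, if $(x,y,t)$ is generic in $C$, then $(x,t)$, $(y,t)$ and $(x,y)$ are generic by (1). Remark \ref{R: submersion} now gives:

\begin{remark}\label{R: F}
Near a generic point, $C$ is the graph $y=F(x,t)$ of a smooth map, with $\partial_xF$ invertible and $\partial_tF$ surjective.
\end{remark}

\section{Limits Along Plane Curves}\label{S: limits}

Let $G$ be the set of generic points of $M$. By Lemma \ref{L: locus}, $G$ is open in $M$ and is locally a smooth $\CR$-definable $n$-manifold.

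\begin{proposition}\label{P: limits}
Let $X\subset M^2$ be $\CR_V$-definable, and suppose $y\in\acl(Ax)$ for all $(x,y)\in X$. If $a,b\in G$ and $(a,b)$ is in the closure of $X$, then $b\in\acl(Aa)$.
\end{proposition}

The idea is that a curve of our family through a bad limit point would look generic to $\CM$, and yet a perturbation of it would gain an intersection point.

\begin{proof}
Add $a$ to $A$, and suppose $b\notin\acl(A)$. By compactness, $X$ lies in an $\CM(A)$-definable set $Z\subset M^2$ with finite vertical fibers. Only finitely many horizontal fibers of $Z$ are infinite, and the fiber over $b$ is not among them. Delete these fibers. Then $(a,b)\in\overline Z$, and the two coordinates of any point of $Z$ are interalgebraic over $A$.

We first move $(a,b)$ to a generic point of the plane. Choose $s\in M^2$ generic over $Ab$, and $c$ with $(b,c)\in C_s$. Then $(b,c,s)$ is generic in $C$ and has rank 3 over $A$. Lemma \ref{L: family}(1) gives
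\[
c\notin\acl(Ab),\qquad c\notin\acl(As),\qquad \rk(s/Ac)=2.
\]
By Lemma \ref{L: coherence}, $c$ is generic over $Ab$, so $p=(a,c)$ is generic. Let
\[
Y=\{(x,w): (x,y)\in Z\text{ and }(y,w)\in C_s\text{ for some }y\}.
\]
This set is $\CM(As)$-definable with finite vertical fibers, so $p\notin Y$. On the other hand $p\in\overline Y$, because $C_s$ is the graph of a continuous map near $(b,c)$.

Choose $t$ generic in $C^p$ over $Abs$. Then $(p,t)$ is generic in $C$. Since $c\in\acl(at)$, we have $\rk(t/As)=\rk(ct/As)=2$. So $C_t\cap Y$ is finite, say of size $d$. There is only one $\CM$-type of rank 2 in $M^2$ over $As$, and therefore
\begin{equation}\label{E: count}
|C_{t'}\cap Y|=d\quad\text{whenever}\quad\rk(t'/As)=2.
\end{equation}
Put $B=Abc$. Over $B$, the tuples $s$ and $t$ each have rank 1 and are independent in $\CM$.

\begin{claim}\label{Cl: generic}
If $(x,w)\in C_t\cap Y$, then $x$ is generic over $Bs$ and over $Bt$.
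\end{claim}

\begin{proof}
The tuple $(s,t)$ is coherent over $Ab$, and $c,x\in\acl(Abst)$. By Lemma \ref{L: coherence}, it is enough to show that $x$ lies in neither $\acl(Bs)$ nor $\acl(Bt)$. Let $y$ witness that $(x,w)\in Y$.

Suppose $x\in\acl(Bs)$. Then $y,w\in\acl(Bs)$, so $t\notin\acl(pxw)$. Lemma \ref{L: family}(3) gives $x,w\in\acl(p)\subset\acl(Ac)$, and hence $y\in\acl(Ac)$. Since $s\in C^{(y,w)}$, this contradicts $\rk(s/Ac)=2$.

Suppose $x\in\acl(Bt)$. Then $y,w\in\acl(Bt)$, so $s\notin\acl(bcyw)$. Lemma \ref{L: family}(3) gives $y\in\acl(bc)$. Thus $x\in\acl(B)$, which we have just excluded.
\end{proof}

\begin{claim}\label{Cl: persist}
If $(x,w)\in C_t\cap Y$, then every neighborhood of $(x,w)$ meets $C_{t'}\cap Y$ for all $t'\in M^2$ sufficiently near $t$.
\end{claim}

\begin{proof}
By Claim \ref{Cl: generic}, $(x,w,t)$ is generic in $C$, and $(x,w)$ is generic in $Y$ over $As$. Near these points, $C$ and $Y$ are graphs of smooth maps $F$ and $h$. By the implicit function theorem, it suffices to show that $h'(x)-\partial_xF(x,t)$ is invertible.

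Also by Claim \ref{Cl: generic}, $t$ is generic in $C^p$ over $px$, and $x\notin\acl(p)$. Lemma \ref{L: family}(3) gives $t\in\acl(pxw)$, so $t$ and $w$ are interalgebraic over $px$. By Remark \ref{R: submersion}, $F(x,\cdot)$ therefore restricts to a local diffeomorphism $C^p\to M$ at $t$.

Next, $t$ is generic in $C^p$ over $Bs$, and $x,w\in\acl(Bst)$. So $\loc(txw/Bs)$ gives a smooth map $\xi$, defined on $C^p$ near $t$, with $\xi(t)=x$ and $h(\xi(t'))=F(\xi(t'),t')$. Differentiating along $C^p$, we get
\[
\bigl(h'(x)-\partial_xF(x,t)\bigr)\,\xi'(t)=\partial_tF(x,t)|_{T_tC^p}.
\]
The right side is invertible, and hence so is the first factor on the left.
\end{proof}

Take disjoint neighborhoods of $p$ and of the $d$ points of $C_t\cap Y$. By Claim \ref{Cl: persist}, $t$ has a neighborhood $W$ such that $C_{t'}\cap Y$ meets each of the latter $d$ neighborhoods whenever $t'\in W$. The projection $C\to M^2$ is a submersion at $(p,t)$ with $n$-dimensional fibers, so $C^{p'}\cap W$ is infinite for all $p'$ near $p$.

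Every neighborhood of $p$ contains infinitely many points of $Y$. By saturation, we can choose $p'\in Y$ near $p$ and outside $\acl(As)$, and then $t'\in C^{p'}\cap W$ outside $\acl(Asp')$. By Lemma \ref{L: family}(2), $p'\in\acl(Ast')$. Thus $\rk(t'/As)=\rk(p't'/As)=2$. But $C_{t'}\cap Y$ has at least $d+1$ points, contradicting \eqref{E: count}.
\end{proof}

\section{The Algebra of Slopes}\label{S: slopes}

\subsection{Local Maps}

\begin{definition}
An \emph{$\CM$-map over $A$} is a smooth $\CR$-definable map $f$, from an open subset of some $G^k$ to $G$, such that $f(x)\in\acl(Ax)$ for every $x$ in its domain. An \emph{$\CM$-map} is an $\CM$-map over some small set.
\end{definition}

The class of $\CM$-maps is closed under composition and under fixing variables. By compactness, the graph of an $\CM$-map over $A$ lies in an $\CM(A)$-definable set with finite fibers over $M^k$. So if $x$ is generic over $A$, the graph agrees with $\loc(x,f(x)/A)$ near $(x,f(x))$. Conversely, if $x$ is generic over $A$ and $y\in G\cap\acl(Ax)$, then $\loc(xy/A)$ is the graph of an $\CM$-map. For example, the maps $F$ of Remark \ref{R: F} are $\CM$-maps.

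\begin{lemma}\label{L: inverse}
Let $f$ be an $\CM$-map over $A$ in one variable.
\begin{enumerate}
\item Only finitely many fibers of $f$ are infinite.
\item If $f'(u)$ is invertible, then $u\in\acl(Af(u))$. Thus the local inverse of $f$ at $u$ is an $\CM$-map.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph lies in an $\CM(A)$-definable set of rank at most 1, and such a set has only finitely many infinite horizontal fibers. This gives (1). In (2), $f$ is injective near $u$, so the same observation gives $u'\in\acl(Af(u'))$ for all $u'\neq u$ near $u$. Apply Proposition \ref{P: limits} to the set of these pairs $(f(u'),u')$.
\end{proof}

\begin{lemma}\label{L: homogeneous}
For any $a,b\in G$, there is an $\CM$-map $\psi$ with $\psi(a)=b$ and $\psi'(a)$ invertible.
\end{lemma}

\begin{proof}
If $(a,b)$ is generic, extend it to a generic point $(a,b,t)$ of $C$ and take $F(\cdot,t)$. In general, compose two such maps through a point generic over $ab$.
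\end{proof}

\textbf{Fix $e\in G$ and a smooth $\CR$-definable chart identifying a neighborhood of $e$ with a neighborhood of $0$ in $R^n$. We write $0$ for $e$.}

\begin{definition}
A \emph{pencil} is an $\CM$-map $Q(u,x)$ with $Q(u,0)=0$, where $u$ ranges over an open subset of some $G^k$ and $x$ ranges over a neighborhood of $0$. Its \emph{slope} at $u$ is the $n\times n$ matrix $\sigma_Q(u)=\partial_xQ(u,0)$.
\end{definition}

The family $C$ supplies both a substitute for subtraction and a pencil of mutually transverse curves.

\begin{lemma}\label{L: subtraction}\hfill
\begin{enumerate}
\item There is an $\CM$-map $(x,x')\mapsto x\ominus x'$, defined near $(0,0)$, with $x\ominus x=0$ and $x\ominus 0=x$. In particular, its derivative at $(0,0)$ is ordinary subtraction.
\item There are $u_0\in G$ and a pencil $Q$, defined near $(u_0,0)$, such that $\sigma_Q(u)-\sigma_Q(u_0)$ is invertible for some $u$ in every neighborhood of $u_0$.
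\end{enumerate}
\end{lemma}

\begin{proof}
Take a generic point $(p,t)$ of $C$ with $p=(e,y)$, and let $F$ describe $C$ near it. Since $\rk(t/p)=1$, some coordinate $u_0$ of $t$ is not in $\acl(p)$. Then $(e,y,u_0)$ is generic and $t\in\acl(eyu_0)$. So $\loc(e,u_0,t/y)$ gives a pair of $\CM$-maps $\tau(x,u)\in M^2$, with $\tau(e,u_0)=t$ and $F(x,\tau(x,u))=y$, such that $u$ is a coordinate of $\tau(x,u)$. Let $\phi=F(\cdot,t)$, and put
\[
H(x,x',u)=\phi^{-1}\bigl(F(x,\tau(x',u))\bigr).
\]
This is an $\CM$-map with $H(x,x,u)=0$ and $H(x,0,u_0)=x$. For (1), set $x\ominus x'=H(x,x',u_0)$.

For (2), set $Q(u,x)=H(x,0,u)$. Let $u$ be near $u_0$ and generic over $pt$, and put $t'=\tau(e,u)$. Then $\dim(ptt')=4n$. As $t'\notin\acl(t)$, Lemma \ref{L: family}(2) gives $p\in\acl(tt')$, so $t$ is generic over $t'$. Thus $\loc(tp/t')$ gives a smooth map $\xi$, defined on $M^2$ near $t$, with $\xi(t)=e$ and $F(\xi(r),t')=F(\xi(r),r)$. Differentiating at $r=t$, we get
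\[
\bigl(\partial_xF(e,t')-\partial_xF(e,t)\bigr)\,\xi'(t)=\partial_tF(e,t).
\]
The right side is surjective. So the first factor on the left, which equals $\phi'(e)\bigl(\sigma_Q(u)-\sigma_Q(u_0)\bigr)$, is invertible.
\end{proof}

\subsection{A Non-Degenerate Pencil}

\textbf{Let $K$ be the $R$-linear span of the matrices $f'(0)$, where $f$ ranges over the one-variable $\CM$-maps with $f(0)=0$.} By the chain rule, $K$ is a unital algebra of $n\times n$ matrices. It contains every slope of every pencil.

\begin{definition}
A \emph{product} is an $\CM$-map $P(u,x)$, defined near $(0,0)\in G^2$, with $P(u,0)=P(0,x)=0$. For $w\in R^n$, write $P[w]=\sigma_P'(0)w$ for the derivative of its slope in the direction $w$.
\end{definition}

Thus $P[w]\in K$, and $(w,v)\mapsto P[w]v$ is the mixed second derivative of $P$ at the origin. The point of the definition is that a product is a pencil in either of its variables.

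\begin{proposition}\label{P: product}\hfill
\begin{enumerate}
\item The matrices $P[w]$, for all products $P$ and all $w\in R^n$, span $K$.
\item There are a product $P$ and a vector $v\in R^n$ such that $w\mapsto P[w]v$ is invertible.
\end{enumerate}
\end{proposition}

\begin{proof}
For $w\in R^n$, let $J_w$ be the span of the matrices $P[w]$. If $f$ and $g$ are one-variable $\CM$-maps fixing $0$, then $f(P(u,g(x)))$ is again a product, and it contributes $f'(0)P[w]g'(0)$ to $J_w$. So each $J_w$ is a two-sided ideal of $K$, and so is their sum $J$.

(1) Take $Q$ and $u_0$ from Lemma \ref{L: subtraction}(2). Given $u_1$ near $u_0$, choose $\psi$ as in Lemma \ref{L: homogeneous} with $\psi(0)=u_1$. Then $Q(\psi(u),x)\ominus Q(u_1,x)$ is a product with slope $\sigma_Q(\psi(u))-\sigma_Q(u_1)$. So the derivative of $\sigma_Q$ at $u_1$ takes values in $J$. It follows that $\sigma_Q$ is constant modulo $J$ near $u_0$. By the choice of $Q$, the ideal $J$ contains an invertible matrix. Its inverse is a polynomial in it, so $J=K$.

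(2) Being finite-dimensional, $K$ has only finitely many maximal two-sided ideals, by the Chinese remainder theorem. For each such ideal $I$, the set $\{w:J_w\subset I\}$ is a linear subspace of $R^n$, and it is proper by (1). Choose $v$ outside all these subspaces. Then $J_v=K$, so the identity is a linear combination of matrices $P_1[v],\dots,P_k[v]$.

The polynomial $\det(\sum_i X_iP_i[v])$ is therefore nonzero, and so it is nonzero at some integer point. The matrices $P[v]$ form an additive group, since $(P_1\ominus P_2)[v]=P_1[v]-P_2[v]$. Hence $P_0[v]$ is invertible for some product $P_0$. Now set $P(u,x)=P_0(x,u)$. By the symmetry of second derivatives, $P[w]v=P_0[v]w$.
\end{proof}

\section{Recovering the Operations}\label{S: operations}

\textbf{Fix $P$ and $v$ as in Proposition \ref{P: product}(2).} We show that every other pencil can be matched with $P$, slope for slope, by an $\CM$-map.

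\begin{proposition}\label{P: matching}
Let $Q(a,x)$ be a pencil defined near the origin of $G^k\times G$, with $\sigma_Q(0)=0$. There is an $\CM$-map $\theta$ with $\theta(0)=0$ and $\sigma_P(\theta(a))=\sigma_Q(a)$ for all $a$ near $0$.
\end{proposition}

\begin{proof}
Let $A$ contain $0$ and be such that $P$ and $Q$ are $\CM$-maps over $A$. For $\epsilon\in R$ and $v'\in R^n$, use the vector operations of the chart to define
\[
\Delta(u,a,\epsilon,v')=
\begin{cases}
\epsilon^{-1}\bigl(P(u,\epsilon v')-Q(a,\epsilon v')\bigr) & \text{if }\epsilon\neq0,\\
\bigl(\sigma_P(u)-\sigma_Q(a)\bigr)v' & \text{if }\epsilon=0.
\end{cases}
\]
By Taylor's formula, $\Delta$ is $C^1$ near $(0,0,0,v)$. At that point it vanishes, and $\partial_u\Delta$ is the invertible map $w\mapsto P[w]v$. By the implicit function theorem, $\Delta=0$ has a continuous $\CR$-definable solution $u=\Theta(a,\epsilon,v')$ on a box around $(0,0,v)$. We have $\Theta(0,0,v)=0$, and $\partial_u\Delta$ is invertible along the solution.

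Fix $a$ and $v'$. For $\epsilon\neq0$, put $x=\epsilon v'$ and $u=\Theta(a,\epsilon,v')$. Then $P(u,x)=Q(a,x)\in\acl(Aax)$, and $\partial_uP(u,x)=\epsilon\,\partial_u\Delta$ is invertible. Lemma \ref{L: inverse}(2), applied to $P(\cdot,x)$, gives $u\in\acl(Aax)$. Letting $\epsilon\to0$, we conclude from Proposition \ref{P: limits} that
\[
\Theta(a,0,v')\in\acl(Aa).
\]

Now let $v'$ vary. The definable map $v'\mapsto\Theta(a,0,v')$ takes values in a small set, so its image is finite by saturation. Being continuous on a box, it is constant; call its value $\theta(a)$. The matrix $\sigma_P(\theta(a))-\sigma_Q(a)$ annihilates an open set of vectors $v'$, so it is zero. Finally, $\theta$ is smooth, as the implicit solution of $\sigma_P(u)v=\sigma_Q(a)v$. Since $\theta(a)\in\acl(Aa)$ for all $a$, it is an $\CM$-map.
\end{proof}

\begin{corollary}\label{C: operations}
The algebra $K$ has dimension $n$ over $R$, and $\sigma_P$ is a diffeomorphism from a neighborhood of $e$ in $M$ to a neighborhood of $0$ in $K$. In this chart, the subtraction and multiplication of $K$ are $\CM$-maps near $(0,0)$.
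\end{corollary}

\begin{proof}
The derivative $w\mapsto P[w]$ of $\sigma_P$ is injective by the choice of $P$. For any product $Q$, Proposition \ref{P: matching} gives $Q[w]=P[\theta'(0)w]$. So the derivative is also surjective onto $K$, by Proposition \ref{P: product}(1). For the last statement, apply Proposition \ref{P: matching} to the pencils $P(a,x)\ominus P(b,x)$ and $P(a,P(b,x))$. Their slopes are $\sigma_P(a)-\sigma_P(b)$ and $\sigma_P(a)\sigma_P(b)$.
\end{proof}

\textbf{From now on, we use $\sigma_P$ to identify a neighborhood of $e$ with a neighborhood of $0$ in $K$.}

\begin{theorem}\label{T: at most 2}
$K$ is a field. In particular, $\dim(M)\leq2$.
\end{theorem}

\begin{proof}
For $a\in K$ near $0$, the linear maps $\lambda_a(x)=ax$ and $\rho_a(x)=xa$ restrict to $\CM$-maps near $0$. Every element of $K$ is a scalar multiple of such an $a$.

If $\lambda_a$ has a nonzero kernel, then all non-empty fibers of its restriction to an open box are infinite. By Lemma \ref{L: inverse}(1), this restriction has finite image, which forces $a=0$. So $K$ has no zero divisors.

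In the original chart, the derivatives at $0$ of the one-variable $\CM$-maps fixing $0$ span $K$. In the new chart they span a conjugate of $K$, which also has dimension $n$. This span contains the $n$-dimensional space $\{\lambda_b:b\in K\}$, so the two are equal. Hence each $\rho_a$ equals some $\lambda_b$. Evaluating at $1$ gives $a=b$, so $K$ is commutative.

Thus $K$ is a field extension of degree $n$ of the real closed field $R$.
\end{proof}

\section{One-Dimensional Relics}\label{S: one}

Choose an infinite set $A\ni0$ and a positive $\delta<1$ such that subtraction and multiplication are $\CM$-maps over $A$ on the $\delta$-ball of $K$. Let $\mm$ be the set of $r\in K$ with $|r|<\delta/k$ for all positive integers $k$. By saturation, $\mm$ is a neighborhood of $0$, and it is closed under both operations. So an integer polynomial with no constant term sends each tuple $\bar r$ from $\mm$ into $\acl(A\bar r)$.

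We will also compute ranks by differentiation. If $x$ is generic over $B$, and $w$ is a tuple from $\acl(Bx)$, then $\loc(xw/B)$ is the graph of a smooth map $f_w$. Remark \ref{R: submersion} and Lemma \ref{L: coherence} give
\begin{equation}\label{E: jacobian}
\operatorname{rank}f_w'(x)=\dim(w/B)=n\cdot\rk(w/B).
\end{equation}

\begin{theorem}\label{T: at least 2}
$\dim(M)\neq1$.
\end{theorem}

\begin{proof}
Suppose $n=1$, so that $K=R$. Choose $(x,y,z,c)\in\mm^4$ generic over $A$, and let $N=\acl(Axyz)$. Near $c$, the map $r\mapsto x+ry$ is an $\CM$-map over $N$. So $(r,x+ry)$ has the same type over $N$ as $(c,x+cy)$ for all $r$ near $c$. Choose $s\in\mm$ generic over $Nc$ and so small that this holds for $r=c'=c+s^2$. By Lemma \ref{L: inverse}(2), $s$ and $c'$ are interalgebraic over $Ac$.

Thus $(c,x+cy)$ and $(c',x+c'y)$ are $\CM$-independent realizations of one $\CM$-type over $N$. This type is stationary, since an infinite algebraically closed subset of $\CM$ is a model. So there is an $\CM$-elementary permutation $\alpha$ of $E=\acl(Ncc')$ which fixes $N$ pointwise and exchanges the two pairs. Put $B=Acc'$. Then $\alpha$ preserves ranks over $B$, the triple $(x,y,z)$ is generic over $B$, and $E=\acl(Bxyz)$.

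For $w\in E$, let $\Omega(w)\subset R^3$ be the row space of the matrix $f_w'(x,y,z)$. By \eqref{E: jacobian},
\begin{equation}\label{E: span}
\dim_R\bigl(\Omega(w_1)+\dots+\Omega(w_k)\bigr)=\rk(w_1\dots w_k/B).
\end{equation}
Let $L=\mathbb Q(c,s)\subset R$. Each point of $\Pp^2(L)$ is represented by some $\ell\in\mathbb Z[c,s]^3$. The corresponding linear form is an $\CM$-map over $B$ near $(x,y,z)$. So $w_\ell=\ell_1x+\ell_2y+\ell_3z$ lies in $E$, and $\Omega(w_\ell)=R\ell$. By \eqref{E: span}, the formula
\[
\Phi([\ell])=\Omega(\alpha(w_\ell))
\]
gives a well-defined map $\Pp^2(L)\to\Pp^2(R)$ which preserves the dimension of the span of any finite set. It fixes the points with integer coordinates, since for these $w_\ell\in N$. It exchanges $[1:c:0]$ and $[1:c':0]$.

We now recall von Staudt's argument that such a map comes from a field homomorphism. Write $(a,b)$ for $[1:a:b]$. Then $\Phi$ restricts to a map $L^2\to R^2$ preserving collinearity. It fixes $(0,0)$ and $(1,1)$, as well as the horizontal, vertical and diagonal points at infinity. Hence $\Phi(a,b)=(\phi(a),\phi(b))$ for some $\phi:L\to R$ fixing $0$ and $1$. The points $(0,b)$ and $(a,a+b)$ lie on a line of diagonal direction, so $\phi$ is additive. The points $(0,0)$, $(1,a)$ and $(b,ab)$ are collinear, so $\phi$ is multiplicative.

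But $\phi$ exchanges $c$ and $c'$. Therefore
\[
\phi(s)^2=\phi(c'-c)=c-c'=-s^2<0,
\]
a contradiction.
\end{proof}

Since $M$ is infinite, $\dim(M)\geq1$. So Theorems \ref{T: at most 2} and \ref{T: at least 2} prove Theorem \ref{T: main}.

\section{Interpreting a Field}\label{S: field}

For Theorem \ref{T: trichotomy} we quote one further result, in the formulation of \cite[\S 2.3]{ElHaPe}.

\begin{fact}[Hrushovski, see \cite{Bou}]\label{F: configuration}
Let $g_1,g_2,g_3,x_1,x_2,x_3$ be tuples in a saturated strongly minimal structure. Suppose that over some set $A$:
\begin{enumerate}
\item The six tuples are pairwise independent and have total rank $5$.
\item Each $g_i$ has rank $2$, each $x_i$ has rank $1$, and $g_1g_2g_3$ has rank $4$.
\item Each of the triples $(g_1,x_1,x_2)$, $(g_2,x_2,x_3)$ and $(g_3,x_1,x_3)$ has rank $3$.
\item For each such triple $(g,x,y)$, the canonical base of the strong type of $xy$ over $Ag$ has rank $2$.
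\end{enumerate}
Then the structure interprets an algebraically closed field.
\end{fact}

\begin{proof}[Proof of Theorem \ref{T: trichotomy}]
We now know that $K\cong R[\sqrt{-1}]$. Keep $A$ and $\mm$ from the start of Section \ref{S: one}, and identify $(a,b)\in\mm^2$ with the affine map $x\mapsto(1+a)x+b$. Choose $(g_1,g_2,x_1)\in\mm^5$ generic over $A$ and the parameters of the chart. Set
\[
g_3=g_2\circ g_1,\qquad x_2=g_1(x_1),\qquad x_3=g_2(x_2).
\]
All six tuples are given by integer polynomials in $(g_1,g_2,x_1)$ with no constant term, and these are $\CM$-maps over $A$. By \eqref{E: jacobian}, the rank over $A$ of any subfamily is the $K$-rank of its Jacobian matrix, which is its transcendence degree over $\mathbb Q$. So (1)--(3) hold, as they do for the generic action of the affine group on a line.

For (4), take $x'$ near $x$ and generic over all the data. Then $(x,g(x))$ and $(x',g(x'))$ have the same type over $\acl(Ag)$. Together they have rank 4 over $A$, again by \eqref{E: jacobian}, since two points determine an affine map. Each has rank 1 over $A$ and the canonical base, so the canonical base has rank at least 2 over $A$. It is algebraic over $Ag$, so its rank is exactly 2.
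\end{proof}

\begin{thebibliography}{99}

\bibitem{Bou}
Elisabeth Bouscaren.
\newblock The group configuration---after E. Hrushovski.
\newblock In {\em The model theory of groups}, volume 11 of {\em Notre Dame Math. Lectures}, pages 199--209. Univ. Notre Dame Press, 1989.

\bibitem{CasOmin}
Benjamin Castle.
\newblock The o-minimal Zilber conjecture in higher dimensions.
\newblock arXiv:2406.09285, 2024.

\bibitem{CasACF0}
Benjamin Castle.
\newblock Zilber's restricted trichotomy in characteristic zero.
\newblock {\em J. Amer. Math. Soc.}, 37(4):1041--1120, 2024.

\bibitem{CasHas}
Benjamin Castle and Assaf Hasson.
\newblock Strongly minimal relics of T-convex fields.
\newblock arXiv:2410.22442, 2024.

\bibitem{CaHaYe}
Benjamin Castle, Assaf Hasson, and Jinhe Ye.
\newblock Zilber's trichotomy in Hausdorff geometric structures.
\newblock arXiv:2405.02209, 2024.

\bibitem{vdD}
Lou van den Dries.
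\newblock {\em Tame topology and o-minimal structures}, volume 248 of {\em London Math. Soc. Lecture Note Series}.
\newblock Cambridge University Press, 1998.

\bibitem{vdDL}
Lou van den Dries and Adam H. Lewenberg.
\newblock $T$-convexity and tame extensions.
\newblock {\em J. Symbolic Logic}, 60(1):74--102, 1995.

\bibitem{ElHaPe}
Pantelis E. Eleftheriou, Assaf Hasson, and Ya'acov Peterzil.
\newblock Strongly minimal groups in o-minimal structures.
\newblock {\em J. Eur. Math. Soc.}, 23(10):3351--3418, 2021.

\bibitem{EvHr}
David M. Evans and Ehud Hrushovski.
\newblock Projective planes in algebraically closed fields.
\newblock {\em Proc. London Math. Soc. (3)}, 62(1):1--24, 1991.

\bibitem{HaKo}
Assaf Hasson and Piotr Kowalski.
\newblock Strongly minimal expansions of $(\mathbb C,+)$ definable in o-minimal fields.
\newblock {\em Proc. London Math. Soc. (3)}, 97(1):117--154, 2008.

\bibitem{HaOnPe}
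Assaf Hasson, Alf Onshuus, and Ya'acov Peterzil.
\newblock Definable one dimensional structures in o-minimal theories.
\newblock {\em Israel J. Math.}, 179:297--361, 2010.

\bibitem{Ing}
A. W. Ingleton.
\newblock Representation of matroids.
\newblock In {\em Combinatorial mathematics and its applications}, pages 149--167. Academic Press, 1971.

\bibitem{Marker}
David Marker.
\newblock {\em Model theory: an introduction}, volume 217 of {\em Graduate Texts in Mathematics}.
\newblock Springer, 2002.

\bibitem{PeSt}
Ya'acov Peterzil and Sergei Starchenko.
\newblock Expansions of algebraically closed fields in o-minimal structures.
\newblock {\em Selecta Math. (N.S.)}, 7(3):409--445, 2001.

\bibitem{Ra}
E. D. Rabinovich.
\newblock {\em Definability of a field in sufficiently rich incidence systems}, volume 14 of {\em QMW Maths Notes}.
\newblock Queen Mary and Westfield College, 1993.

\end{thebibliography}
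\end{document}
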